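\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sch}{\mathsf{S}}
\newcommand{\dv}{\operatorname{dvol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\nt}[1]{\|#1\|_{(2)}}
\newcommand{\nz}[1]{\|#1\|_{(0)}}

\title[Einstein manifolds with prescribed fundamental group]{Four-dimensional Einstein manifolds with prescribed fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finitely presented group is the fundamental group of a closed Einstein four-manifold. In particular, the existence of a metric which is critical for all quadratic curvature functionals places no restriction on the fundamental group in dimension four.
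\end{abstract}

\maketitle

\section{Introduction}

One way of selecting a metric on a manifold is to require it to be critical for a curvature functional. A basic question about any such condition is how much it says about the topology. For quadratic curvature functionals in dimension four, the homogeneous solutions were classified by Brozos-V\'azquez, Caeiro-Oliveira, Garc\'ia-R\'io and V\'azquez-Lorenzo \cite{BCGV}. Those which are critical for all the functionals at once turn out to be symmetric.

Here we remove homogeneity and work on closed manifolds. We show that the rigidity then disappears, even for Einstein metrics: their fundamental groups are arbitrary.

\subsection{Critical metrics for quadratic curvature functionals}

Let $R$, $\rho$ and $\tau$ be the curvature tensor, the Ricci tensor and the scalar curvature. On a closed four-manifold the Chern--Gauss--Bonnet formula reduces the study of quadratic curvature functionals to that of
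\[
\mathcal{S}(g)=\int_M\tau^2\dv_g
\qquad\text{and}\qquad
\mathcal{F}_t(g)=\int_M\{\|\rho\|^2+t\tau^2\}\dv_g .
\]
Einstein metrics are critical for all of them \cite{Besse}. They are also the zeros of the non-negative functional $\mathcal{F}_{-1/4}$, and
\begin{equation}\label{eq:GB}
\int_M\|R\|^2\dv_g=32\pi^2\chi(M)+4\,\mathcal{F}_{-1/4}(g).
\end{equation}

By \cite{BCGV}, a homogeneous $\mathcal{F}_t$-critical metric with $t\geq-1/4$ is Einstein or locally homothetic to $\mathbb{S}^2\times\mathbb{H}^2$, and so it is locally symmetric \cite{Jensen}. The fundamental group of a compact quotient is therefore a lattice in a Lie group from a short list. For the single value $t=-1/3$, which corresponds to the Weyl functional, Taubes \cite{Taubes} showed that inhomogeneous critical metrics are abundant. His anti-self-dual manifolds realize every finitely presented group.

\subsection{Einstein four-manifolds}

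To our knowledge, no result of this kind was available for Einstein metrics. We refer to \cite{Besse,LeBrun} for an account of the subject. Closed Einstein four-manifolds of positive scalar curvature have finite fundamental group. This applies in particular to the recent examples on connected sums of copies of $\mathbb{S}^2\times\mathbb{S}^2$ in \cite{BL,LS,Ozuch}. Ricci-flat ones have virtually Abelian fundamental group.

The main sources of examples with negative scalar curvature are locally symmetric spaces, K\"ahler--Einstein surfaces, the branched covers of Fine and Premoselli \cite{FP}, and the Dehn fillings of Anderson \cite{Anderson} and Bamler \cite{Bamler}. Up to finite covers, all of these are K\"ahler or aspherical, and their fundamental groups are correspondingly special.

\subsection{Closing hyperbolic cusps}\label{ss:closing}

Let $X$ be a complete connected hyperbolic four-manifold of finite volume with $\nu\geq1$ cusps, all of whose cross-sections are tori. In each cusp choose a basis $(a_1,a_2,a_3)$ of the fundamental group of the cross-section, and write $\mathbf a$ for the collection of these bases.

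Let $\mathcal{C}$ be the result of surgery on $D^2\times\mathbb{S}^1\times\mathbb{S}^1$ along a circle $\{\mathrm{pt}\}\times\{\mathrm{pt}\}\times\mathbb{S}^1$, with the product framing. Truncate the cusps of $X$. Attach a copy of $\mathcal{C}$ to each boundary torus by the linear map which sends the three circle factors of $\partial \mathcal{C}$ to $a_2$, $a_3$ and $a_1$, in this order. We denote the resulting closed manifold by $M(X,\mathbf a)$. Each cap kills two generators of the cusp group, so that
\begin{equation}\label{eq:pi1}
\pi_1(M(X,\mathbf a))=\pi_1(X)\big/\langle\!\langle a_1,a_2\text{ in every cusp}\rangle\!\rangle,
\quad
\chi(M(X,\mathbf a))=\chi(X)+2\nu .
\end{equation}

\subsection{Summary of results}

The main result of the paper is the following.

\begin{theorem}\label{th:groups}
For every finitely presented group $\pi$ there are closed orientable four-manifolds with fundamental group $\pi$, and with arbitrarily large Euler characteristic, each of which carries infinitely many pairwise non-homothetic Einstein metrics of negative scalar curvature.
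\end{theorem}

It is deduced from a general existence theorem.

\begin{theorem}\label{th:filling}
For every $X$ and $\mathbf a$ as in Section~\ref{ss:closing}, the manifold $M(X,\mathbf a)$ carries a sequence of metrics with $\rho=-3g$ whose diameters tend to infinity.
\end{theorem}

In \cite{Anderson,Bamler} each cusp is closed by killing one curve, which has to be long. In Theorem~\ref{th:filling} two curves are killed in each cusp, and there is no condition on their lengths. It is the possibility of killing short curves that gives control of the fundamental group.

The idea is to fill first along the long slope $na_1+a_2$. Near the core of this filling the circles in the class $a_1$ have length of order $n^{-2}$, while the space of these circles has size $n^{-1}$. There is thus room to replace one circle by a small copy of the Riemannian Schwarzschild metric, in which it bounds a disc. The position of this copy is then determined by a finite-dimensional variational problem.

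Several ingredients come from earlier work. The first filling is that of Anderson. The use of an $L^2$ estimate in Einstein gluing problems is in the spirit of \cite{FP}. Asymptotically locally flat spaces were glued into collapsed circle fibrations in the hyperk\"ahler constructions of Biquard--Minerbe \cite{BM} and Foscolo \cite{Foscolo}. Periodic arrays of Schwarzschild black holes appear in \cite{Myers,KN}. The variational reduction goes back to Floer and Weinstein \cite{FW}. The hyperbolic manifolds we use are built from the three-colouring of the ideal $24$-cell, as in the work of Kolpakov and Martelli \cite{KM}.

\subsection{Structure of the paper}

Approximate Einstein metrics on $M(X,\mathbf a)$ are constructed in Section~\ref{se:approx}. The decaying infinitesimal deformations of the Schwarzschild metric are determined in Section~\ref{se:sch}, and they are used in Section~\ref{se:linear} to invert the linearized equation. Theorem~\ref{th:filling} is proved in Section~\ref{se:solve}, and Theorem~\ref{th:groups} in Section~\ref{se:groups}.

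We write $\Delta=\nabla^*\nabla$, $\delta=-\operatorname{div}$, $\delta^*$ for the adjoint of $\delta$, and $R[h]_{ij}=R_{ikj\ell}h^{k\ell}$, with $R[g]=\rho$. We also set
\[
E(g)=\rho+3g,\qquad Gh=h-\tfrac12(\tr h)g,\qquad B=\delta G,\qquad Lh=\Delta h-2R[h].
\]
On one-forms we put $P=\Delta+3$. The symbol $*$ between tensors denotes a contraction with bounded coefficients. We will use the standard identities
\begin{equation}\label{eq:ident}
BE(g)=0,\quad 2B\delta^*\xi=P\xi-E(\xi),\quad DE_g(h)=\tfrac12Lh-\delta^*Bh+E*h .
\end{equation}
A smooth function $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$ is fixed throughout. The integer $n$ is large and even. The constants implicit in $O(\cdot)$, $\lesssim$ and $\approx$ are independent of $n$ and of the position parameter $p$ introduced below, and $o(1)$ is uniform in $p$.

\section{Approximate Einstein metrics}\label{se:approx}

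The constructions of this section are carried out in all the cusps at the same time, and we omit the index which labels them.

\subsection{The Dehn filling}

Write the cusp as $(0,2]\times T$ with metric $r^{-2}dr^2+r^2g_T$, where $(T,g_T)$ is the flat torus with lattice $\Z a_1\oplus\Z a_2\oplus\Z a_3$. Put
\[
\varphi=na_1+a_2,\qquad r_n=\frac{4\pi}{3|\varphi|}\approx n^{-1}.
\]
Choose orthonormal linear coordinates $(x_0,x_1,x_2)$ for $g_T$ such that $\partial_{x_0}$ points along $\varphi$ and $x_2$ vanishes on $a_1$ and $a_2$. On $[r_n,2]\times T$ consider
\[
\bar g=V^{-1}dr^2+V\,dx_0^2+r^2(dx_1^2+dx_2^2),\qquad V=r^2-\chi(2r)\,\frac{r_n^3}{r}.
\]
Since $V'(r_n)|\varphi|=4\pi$, collapsing the circles parallel to $\varphi$ at $r=r_n$ gives a smooth metric on $D^2\times T^2$. It is hyperbolic for $r\geq1$, and so it defines a metric $\bar g$ on the closed Dehn filling $\bar X$ of $X$. We extend $r$ smoothly to the rest of $\bar X$, with values in $[1,2]$ and independently of $n$.

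Let $d$ be the distance to the core tori $\{r=r_n\}$. On $\{r\leq\frac12\}$ we have
\begin{equation}\label{eq:rd}
r=r_n\cosh^{2/3}(\tfrac32d),\qquad \dv_{\bar g}=\tfrac12r_n^3\sinh(3d)\,dd\,\dv_T .
\end{equation}
Set $\mu=r_n^3r^{-3}=\cosh^{-2}(\frac32d)$ on this region, and $\mu=0$ elsewhere. On $\{r\leq\frac12\}$ the curvature operator is diagonal in the coordinate frame. The planes $(r,x_0)$ and $(x_1,x_2)$ have curvature $-1+\mu$, and the other four have curvature $-1-\mu/2$.

Hence $E(\bar g)$ is supported in $\{\frac12\leq r\leq1\}$, where it is $O(n^{-3})$ together with its derivatives. The curvature of $\bar g$, the form $d\log r$ and their covariant derivatives are bounded uniformly in $n$. Moreover
\begin{equation}\label{eq:vol}
\operatorname{vol}B(q,1)\approx r(q)^3\qquad\text{for all }q\in\bar X .
\end{equation}

\subsection{The collapsed circle action}

The constant vector field $a_1$ on $T$ defines a Killing field $K$ on the filled cusp. It generates a free action of $\R/\Z$, because $\{\varphi,a_1,a_3\}$ is a basis of the lattice. Its orbits in $\{d\leq1/n\}$ form a compact solid torus. For such an orbit $p$, let $\ell=\ell(p)$ be its length. Choose $q\in p$ and an orthonormal basis of $K_q^\perp$, and define
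\[
\Psi_p(y,x)=\exp(xK)\cdot\exp_q(\ell y),\qquad y\in\R^3,\quad x\in\R/\Z .
\]

\begin{lemma}\label{le:charts}
There are positive constants $\ell_*$ and $\varepsilon_0$ with the following properties.
\begin{enumerate}
\item[(i)] $n^4\ell^2=\ell_*^2+4\pi^2(nd)^2+o(1)$.
\item[(ii)] $\Psi_p$ is an embedding on $\{|y|\leq\varepsilon_0n\}$. The metric $\ell^{-2}\Psi_p^*\bar g$ is independent of $x$ and equals $|dy|^2+dx^2+O(|y|/n)$. The derivatives of order $j\geq1$ of its coefficients are $O(n^{-j})$.
\item[(iii)] Let $p(t)$ move with initial velocity $\ell v$, where $v\in\R^3$ is a unit vector. The charts can be chosen so that, at $t=0$,
\[
\partial_t(\Psi_{p(t)}^{-1}\circ\Psi_{p(0)})=-v+O\big(\tfrac{1+|y|}{n}\big),\quad
\partial_t\log\ell=O(\tfrac1n),\quad
\partial_t(\ell^{-2}\Psi_p^*\bar g)=O(\tfrac1n).
\]
The $y$-derivatives of order $j\geq1$ of the first and last expressions are $O(n^{-j})$.
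\end{enumerate}
\end{lemma}

\begin{proof}
Pass to the universal cover of the filled cusp and multiply $\bar g$ by $n^2$. On bounded neighbourhoods of a point of the core, these metrics converge smoothly to the Euclidean metric on $\mathbb{C}\times\R^2$. Here $\mathbb{C}$ is the normal plane to the core, and $\R^2$ has coordinates $(nr_nx_1,nr_nx_2)$.

We have $nK=\varphi-a_2$, and $\varphi$ is $2\pi$ times the rotation field of $\mathbb{C}$. The $x_0$-component of $a_2$ is a rotation of angular speed $O(1/n)$, and its $x_2$-component is zero. Its $x_1$-component is a translation whose speed has a positive limit $\ell_*$, since $a_1$ and $a_2$ are linearly independent. Thus $nK$ converges smoothly to the generator of a screw motion, whose length at $w\in\mathbb{C}$ is $(\ell_*^2+4\pi^2|w|^2)^{1/2}$. The length of $nK$ for $n^2\bar g$ is $n^2\ell$, which proves (i).

The limiting flow is free and proper. So its flow-box coordinates, and those of the flows of $nK$, are defined on a tube of uniform radius about an orbit. They depend smoothly on $q$, with uniform bounds. In our notation these coordinates are $n\ell(y,x)$, where $n\ell\approx1/n$, and in (iii) the point $q$ moves with speed $n\ell$. This gives all the estimates in (ii) and (iii).

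Finally, the deck group is generated by the time-one flow of $K$ and by $a_3$. The coordinate $nr_nx_2$ is preserved by the flow, and $a_3$ shifts it by an amount with non-zero limit. Therefore a sufficiently thin tube descends to an embedded tube in $\bar X$.
\end{proof}

\subsection{The surgery}

Let $\Sch=\R^2\times\mathbb{S}^2$ carry the Ricci-flat Schwarzschild metric
\[
g_\Sch=\Big(1-\frac{2m}{z}\Big)dx^2+\Big(1-\frac{2m}{z}\Big)^{-1}dz^2+z^2g_{\mathbb{S}^2},\qquad z\geq2m,\quad x\in\R/\Z,
\]
where $m=1/(8\pi)$ makes the metric smooth at $z=2m$. Introduce isotropic coordinates $y$ by $z=|y|(1+m/(2|y|))^2$. Then $|y|\geq m/2$ is a function on $\Sch$, and
\begin{equation}\label{eq:iso}
g_\Sch=|dy|^2+dx^2+\frac{2m}{|y|}\,(|dy|^2-dx^2)+O(|y|^{-2}),
\end{equation}
with the corresponding decay of derivatives.

Let $\mathcal{P}$ be the product over the cusps of the solid tori of orbits in $\{d\leq1/n\}$. For $p\in\mathcal{P}$, remove $\Psi_p\{|y|\leq1\}$ from each filled cusp and glue in $\{|y|<2\}\subset\Sch$ by means of $\Psi_p$. Call the result $M_p$. Put $N=n^{1/3}$ and define a metric $g_p$ on $M_p$ by
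\[
g_p=\chi(|y|/N)\,\ell^2g_\Sch+(1-\chi(|y|/N))\,\Psi_p^*\bar g
\]
on $\{|y|\leq2N\}$, and by $g_p=\bar g$ elsewhere. Since $O(3)\times\R/\Z$ acts on $\Sch$ by isometries, $(M_p,g_p)$ does not depend on the choices made in defining $\Psi_p$.

\begin{remark}\label{re:diffeo}
The manifold $M_p$ is diffeomorphic to $M(X,\mathbf a)$. Indeed, it is obtained as in Section~\ref{ss:closing}, with $a_2$ replaced by $na_1+a_2$. Let $\alpha$ be the polar angle on $D^2$, and consider the circle action on $\mathcal{C}$ which extends the rotation of the last factor. As $n$ is even, it suffices to show that the diffeomorphism of $\partial\mathcal{C}$ given by acting with angle $2\alpha$ extends to $\mathcal{C}$.

Perform the surgery over the centre of $D^2$. The same formula then defines a diffeomorphism of $\mathcal{C}\setminus\Sigma$, where $\Sigma$ is the two-sphere lying over the centre of $D^2$. The circle rotates $\Sigma$. On the boundary of a tubular neighbourhood $\Sigma\times D^2$, the diffeomorphism is given by the loop of rotations through $2\alpha$. This loop is null-homotopic in $SO(3)$, so the diffeomorphism extends over $\Sigma\times D^2$.
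\end{remark}

\subsection{Weighted norms}

On both $\bar X$ and $M_p$ we define a scale $s$ and a weight $\sigma$ by
\[
\begin{array}{lll}
s=\ell\,(1+|y|), & \sigma=(1+|y|)^{-1} & \text{on the tubes }\{|y|\leq\varepsilon_0n\},\\[2pt]
s=\min\{1,d+n^{-1}\},\quad & \sigma=n^{-3}r^{-2}\quad & \text{elsewhere}.
\end{array}
\]
At the boundary of a tube all four expressions are comparable to $1/n$. Note also that $n^{-3}r^{-2}\lesssim\sigma\lesssim1$ everywhere.

For both metrics we have $|\nabla^jR|\lesssim s^{-2-j}$. Moreover, $s$ and $\sigma$ vary by bounded factors on balls of radius $\varepsilon s$, for a small fixed $\varepsilon$. We pull tensors back by the exponential map to such a ball in the tangent space, and denote by $|h|_{j,1/2}$ the $C^{j,1/2}$ norm there, with each derivative weighted by the corresponding power of $s$. Interior Schauder estimates then hold with uniform constants, in spite of the collapse. We set
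\[
\nt{h}=\sup\sigma^{-3/4}|h|_{2,1/2},\qquad \nz{f}=\sup s^2\sigma^{-7/8}|f|_{0,1/2}.
\]

Since $N^2\leq n$, Lemma~\ref{le:charts} and \eqref{eq:iso} give
\begin{equation}\label{eq:close}
s^j|\nabla^j(g_p-\bar g)|\lesssim\sigma\qquad\text{on }\{|y|\geq2\}.
\end{equation}
The tensor $E(g_p)$ equals $3g_p$ on $\{|y|\leq N\}$. It is $O(s^{-2}N^{-1})$ on $\{N\leq|y|\leq2N\}$ and $O(n^{-3})$ on $\{\frac12\leq r\leq1\}$, and it vanishes elsewhere. Therefore
\begin{equation}\label{eq:error}
\nz{E(g_p)}\lesssim N^{-1/8}.
\end{equation}

\section{Infinitesimal deformations of the Schwarzschild metric}\label{se:sch}

The functions $u_i=(z-m)\,y_i/|y|$, $i=1,2,3$, are smooth and harmonic on $\Sch$, and $\nabla u_i=\partial_{y_i}+O(|y|^{-1})$. Since $\Sch$ is Ricci-flat, the Hessians
\[
H_i=\nabla^2u_i=O(|y|^{-2})
\]
are trace-free and divergence-free, and $LH_i=0$. They are non-zero, because $\Sch$ has no parallel vector fields. By $O(3)$-equivariance, $\langle H_i,H_j\rangle_{L^2}=c_0\delta_{ij}$ with $c_0>0$.

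We will use the classical analysis of the linearized Ricci-flat equation on this background \cite{RW,Zerilli}, in the covariant form of \cite{GS,ST,MP}. It consists of local identities on the two-dimensional base of the warped product, which are valid in either signature. Let $h$ be a solution belonging to the spherical harmonics of a fixed degree $l$ and parity. The facts we need are the following.

\begin{enumerate}
\item[(a)] Suppose $l\geq2$. To each harmonic there corresponds a master function $\psi$ on the base $\R^2$, with $|\psi|\lesssim\sum_{j\leq3}z^{j+1}|\nabla^jh|$, and $h$ is a Lie derivative of the metric if these functions vanish. They satisfy $\Delta\psi+V_l\psi=0$, where, with $\eta=(l-1)(l+2)$,
\[
V_l=\frac{\eta+2}{z^2}-\frac{6m}{z^3}
\quad\text{or}\quad
V_l=\frac{\eta^2(\eta+2)z^3+6m\eta^2z^2+36m^2\eta z+72m^3}{z^3(\eta z+6m)^2}
\]
for odd and even parity, respectively. In both cases $V_l>0$ for $z\geq2m$.
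\item[(b)] Suppose $l=1$ and the parity is odd. Then $h$ is a sum of symmetric products $z^2A\odot\omega$, where $A$ is a one-form on the base and $\omega$ is a Killing form of $\mathbb{S}^2$. The function $z^4\star dA$ is constant, and $h$ is locally a Lie derivative if these constants vanish.
\item[(c)] If $l=1$ and the parity is even, then $h$ is locally a Lie derivative on $\{z>2m\}$. If $l=0$, the same is true after subtracting a multiple of the variation of the mass.
\end{enumerate}

\begin{lemma}\label{le:kernel}
If $Lh=0$ on $\Sch$ and $h=O(|y|^{-3/4})$, then $h\in\operatorname{span}\{H_1,H_2,H_3\}$.
\end{lemma}

\begin{proof}
The tensor $h$ is real analytic, and $\nabla^jh=O(|y|^{-3/4-j})$ by elliptic estimates. Since $\Sch$ is Ricci-flat, $\Delta\tr h=0$ and $\Delta\delta h=0$. The maximum principle gives $\tr h=0$ and $\delta h=0$, so $h$ solves the linearized Ricci-flat equation. Projecting onto the isotypic components of $O(3)$, we may assume that $h$ has fixed degree and parity.

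We first show that $h-cg_\Sch$ is a Lie derivative on some open set, for a constant $c$. In case (a), $\psi=O(z^{1/4})$, while $z^{1/2}$ is superharmonic on the base for $z>6m$. Comparison with $\max_{z\leq6m}|\psi|+\epsilon z^{1/2}$ shows that $|\psi|$ attains its maximum. As $V_l>0$, we get $\psi=0$. In case (b), $A=O(z^{-7/4})$ and the circles $\{z=\mathrm{const}\}$ have bounded length. Hence $\int_{\R^2}dA=0$, and the constant vanishes. In case (c) it suffices to note that $g_\Sch$ is itself a solution which changes the mass.

The equation $\mathcal{L}_Yg_\Sch=h-cg_\Sch$ prolongs to a linear total differential system for $(Y,\nabla Y)$ with analytic coefficients, namely
\[
\nabla^2Y=\textstyle\sum\pm\frac12\nabla h+R*Y ,
\]
where the sum runs over three permutations of the indices. So a local solution can be continued along every path, as in \cite{Nomizu}. Since $\Sch$ is simply connected, $Y$ is globally defined.

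Now $R=O(|y|^{-3})$. Integration along radial geodesics gives $Y=O(|y|)$ and $\nabla Y=O(1)$. In the coordinates $(y,x)$ we then have $\partial^2Y=O(|y|^{-7/4})$, and hence $\partial Y=\Omega+O(|y|^{-3/4})$ for a constant matrix $\Omega$ with $\Omega+\Omega^T=-c\operatorname{Id}$. Periodicity in $x$ forces $\Omega\,\partial_x=0$. Thus $c=0$ and $\Omega\in\mathfrak{so}(3)$. After subtracting a rotational Killing field we have $\partial Y=O(|y|^{-3/4})$ and $Y=O(|y|^{1/4})$.

Since $Bh=0$, we have $\Delta Y=0$. The Euclidean Laplacian of the components of $Y$ is therefore $O(|y|^{-11/4})$. Their averages over $x$ have sublinear growth in $\R^3$, so they tend to constants, and they differ from the components by $O(|y|^{-3/4})$. Subtracting a combination of the harmonic fields $\nabla u_i$ and $\partial_x$ leaves a harmonic field which tends to zero, and which therefore vanishes. Hence $h=\mathcal{L}_Yg_\Sch$ is a combination of the $H_i$.
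\end{proof}

\section{The linearized Einstein equation}\label{se:linear}

We begin with the operators $\bar L$ and $\bar P$ of the metric $\bar g$ on $\bar X$.

\begin{lemma}\label{le:L2}
For large $n$ and every symmetric two-tensor $h$ on $\bar X$,
\[
\mathcal{A}:=\int\langle\bar Lh,h\rangle\gtrsim\int|h|^2 .
\]
\end{lemma}

\begin{proof}
Koiso's Weitzenb\"ock formula (see \cite[Chapter 12]{Besse}) reads
\[
\int\big\{\tfrac12|d^\nabla h|^2+|\delta h|^2\big\}=\int\big\{|\nabla h|^2+\langle\rho\circ h,h\rangle-\langle R[h],h\rangle\big\}.
\]
Hence $\mathcal{A}\geq-\int\langle\rho\circ h+R[h],h\rangle$. On $\{r\leq\frac12\}$ the eigenvalues of $R[\cdot]$ are $-3$, $1-\mu$, $1+\mu/2$ and $1+2\mu$. Elsewhere they are at most $1+O(n^{-3})$. It follows that $\mathcal{A}\geq\int(1-\mu)|h|^2$.

Consider the vector field $W=\chi(2d)\,d\,\nabla d$. By \eqref{eq:rd}, $1\leq\operatorname{div}W+C(1-\mu)$ and $|W|^2\lesssim1-\mu$. Moreover $\int|\nabla h|^2\lesssim\mathcal{A}+\int|h|^2$. Thus
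\[
\int|h|^2\leq2\int|W||h||\nabla h|+C\mathcal{A}\lesssim\mathcal{A}^{1/2}\Big(\mathcal{A}+\int|h|^2\Big)^{1/2}+\mathcal{A},
\]
and the claim follows.
\end{proof}

\begin{lemma}\label{le:background}
For large $n$ we have $\nt h\lesssim\nz{\bar Lh}$ and $\nt\xi\lesssim\nz{\bar P\xi}$ on $\bar X$.
\end{lemma}

\begin{proof}
We treat $\bar L$. The argument for $\bar P$ is the same, the $L^2$ estimate being obvious. Consider the functions
\begin{align*}
U_1&=\chi\big(\tfrac{2|y|}{\varepsilon_0n}\big)(1+|y|^2)^{-7/16},\\
U_2&=n^{-13/16}\chi(2d)\big(2-(d^2+n^{-2})^{1/32}\big),\\
U_3&=n^{1/16}(n^{-3}r^{-2})^{7/8}.
\end{align*}

The function $(1+|y|^2)^{-7/16}$ is strictly superharmonic on $\R^3$, with Laplacian comparable to $(1+|y|^2)^{-23/16}$. We fix $\varepsilon_0$ small enough that, by Lemma~\ref{le:charts}--(ii), $\Delta U_1\gtrsim s^{-2}\sigma^{7/8}$ on $\{|y|\leq\varepsilon_0n/2\}$. On the rest of the tube, $|\Delta U_1|\lesssim n^{2-7/8}$.

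For a function $F(d)$ with $F'\geq0$, \eqref{eq:rd} gives $-\Delta F=F''+3\coth(3d)F'\geq F''+F'/d$. Consequently
\[
\Delta U_2\gtrsim n^{-13/16}(d^2+n^{-2})^{\frac1{32}-1}\geq n^{-7/8}(d^2+n^{-2})^{-1}\qquad\text{on }\{d\leq\tfrac12\}.
\]
Elsewhere $|\Delta U_2|\lesssim U_3$. Finally, $|\Delta U_3|\lesssim U_3$. We may therefore choose constants $A$, $C_1$, $C_2$, independent of $n$, so that $U=U_1+C_1U_2+C_2U_3$ satisfies
\[
(\Delta+A)U\gtrsim s^{-2}\sigma^{7/8}.
\]

Let $\nz{\bar Lh}=1$, and write $h=h_1+h_2$ with $(\Delta+A)h_1=\bar Lh$. Kato's inequality and the maximum principle give $|h_1|\lesssim U$. The remainder satisfies $\bar Lh_2=Ah_1+2R[h_1]$, so $\|h_2\|_{L^2}\lesssim\|U\|_{L^2}$ by Lemma~\ref{le:L2}.

We have $U_2\lesssim U_3$, and $\int U_3^2\lesssim n^{-37/8}$ by \eqref{eq:rd}. For $j=2,3$,
\[
\int U_1^j\lesssim n^{-8}\int_0^n(1+t)^{2-7j/8}dt\lesssim n^{-5-7j/8}\lesssim\int_{\{d\leq1\}}U_3^j .
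\]
Hence $\|h_2\|_{L^2}\lesssim n^{-37/16}$, and the average of $U^3$ over any ball $B(q,1)$ is $O(U_3(q)^3)$.

Now $\Delta|h_2|\lesssim|h_2|+U$ weakly. As the Ricci curvature is bounded, the volume-normalized Sobolev inequality holds on unit balls with a uniform constant \cite{SC}. Moser iteration then bounds $|h_2(q)|$ by the $L^2$-average of $h_2$ plus the $L^3$-average of $U$ over $B(q,1)$. By \eqref{eq:vol},
\[
|h_2|\lesssim n^{-37/16}r^{-3/2}+U_3\lesssim(n^{-3}r^{-2})^{3/4}\lesssim\sigma^{3/4}.
\]
Since also $U\lesssim\sigma^{3/4}$, we obtain $|h|\lesssim\sigma^{3/4}$. The Schauder estimates complete the proof.
\end{proof}

We now turn to $(M_p,g_p)$. Let $D_1\geq2$ be a large constant, to be fixed in Section~\ref{ss:critical}. In each cusp define the $(0,2)$-tensors
\[
\kappa_i=\chi(|y|/D_1)\,H_i,\qquad i=1,2,3 .
\]
For large $n$ they are supported where $g_p=\ell^2g_\Sch$. So they are trace-free, and $\nz{\kappa_i}$ is bounded in terms of $D_1$. For $\lambda\in\R^{3\nu}$, let $\kappa_\lambda$ be the corresponding linear combination over all the cusps. We write $h\perp\kappa$ if $h$ is $L^2$-orthogonal to all these tensors.

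\begin{proposition}\label{pr:linear}
The following hold on $(M_p,g_p)$ for large $n$.
\begin{enumerate}
\item[(i)] For each $f\in C^{0,1/2}$ there is a unique pair $(h,\lambda)$ with $Lh=f+\kappa_\lambda$ and $h\perp\kappa$. It satisfies $\nt h+|\lambda|\leq C(D_1)\nz f$.
\item[(ii)] Every one-form satisfies $\nt\xi\lesssim\nz{P\xi}$, with a constant independent of $D_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a constant $D\geq2$, regard $h'=(1-\chi(|y|/D))h$ as a tensor on $\bar X$. By \eqref{eq:close},
\[
\nz{(\bar L-L)h'}\lesssim\sup_{|y|\geq D}\sigma^{1+\frac34-\frac78}\,\nt h\lesssim D^{-7/8}\nt h .
\]
The commutator of $L$ with the cut-off is supported in $\{|y|\leq2D\}$. On that region we apply interior Schauder estimates. Fixing $D$ large and using Lemma~\ref{le:background} for $h'$, we get
\begin{equation}\label{eq:apriori}
\nt h\lesssim\nz{Lh}+\sup_{|y|\leq3D}|h| .
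\end{equation}

Suppose the estimate in (i) fails. Then there are solutions, with $n\to\infty$, such that $\nt h+|\lambda|=1$ and $\nz f\to0$. In each cusp a subsequence of the tensors $\ell^{-2}h$ converges in $C^2_{\mathrm{loc}}(\Sch)$. The limit satisfies
\[
Lh=\textstyle\sum_i\lambda_i\kappa_i,\qquad h=O(|y|^{-3/4}),\qquad h\perp\kappa .
\]
We pair the equation with $H_j$ and integrate by parts. The boundary terms are $O(|y|^{-7/4})$, and the matrix $\langle\kappa_i,H_j\rangle_{L^2}$ is positive definite. Hence the limit of $\lambda$ is zero. By Lemma~\ref{le:kernel} the limit of $h$ is a combination of the $H_i$, and it vanishes because $h\perp\kappa$. This contradicts \eqref{eq:apriori}.

The map $(h,\lambda)\mapsto(Lh-\kappa_\lambda,\langle h,\kappa_i\rangle_{L^2})$ is Fredholm of index zero. We have shown that it is injective, so it is bijective. This proves (i).

The analogue of \eqref{eq:apriori} holds for $P$. In this case the limit is a decaying solution of $\Delta\xi=0$ on $\Sch$, which vanishes by the maximum principle. This proves (ii).
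\end{proof}

\section{Einstein metrics on $M(X,\mathbf a)$}\label{se:solve}

In this section we prove Theorem~\ref{th:filling}. Operators, norms and inner products refer to $g=g_p$ unless otherwise indicated.

\subsection{Reduction to finite dimensions}

The functional $I(g)=\int(\tau+6)\dv_g$ has first variation $I'(g)k=-\int\langle GE(g),k\rangle\dv_g$. We fix the gauge by considering
\[
J_p(h)=I(g_p+h)-\tfrac12\int|Bh|^2\dv_{g_p}.
\]
Its derivative is $J_p'(h)k=-\int\langle G\Phi(h),k\rangle\dv_{g_p}$, where
\[
\Phi(h)=T_hE(g_p+h)+\delta^*Bh .
\]
Here $T_h$ is an algebraic operator, depending smoothly on $h$ with $T_0=\operatorname{Id}$, which accounts for the change of metric in the pairing. By \eqref{eq:ident},
\[
\Phi(h)=E(g_p)+\tfrac12Lh+E(g_p)*h+Q(h).
\]
The term $Q(h)$ is a sum of terms $h*\nabla^2h$, $\nabla h*\nabla h$ and $R*h*h$, with coefficients depending smoothly on $h$. Since $\sigma^{3/2}\lesssim\sigma^{7/8}$, for small $h$ and $h'$ we have
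\[
|Q(h)|\lesssim s^{-2}\sigma^{3/2}\nt h^2,\qquad
\nz{Q(h)-Q(h')}\lesssim(\nt h+\nt{h'})\nt{h-h'} .
\]
Also $\nz{E(g_p)*h}\lesssim\nz{E(g_p)}\nt h$.

Proposition~\ref{pr:linear}, the estimate \eqref{eq:error} and the contraction principle now give, for large $n$ and every $p\in\mathcal{P}$, a solution $(h_p,\lambda)$ of
\begin{equation}\label{eq:reduced}
\Phi(h_p)=\kappa_\lambda,\qquad h_p\perp\kappa,\qquad \nt{h_p}+|\lambda|\leq C(D_1)N^{-1/8}.
\end{equation}
It is unique in a ball of fixed radius, and it is smooth by elliptic regularity. By the implicit function theorem it depends smoothly on $p$, once nearby manifolds $M_p$ are identified as in Section~\ref{ss:critical}. We obtain a smooth function
\[
\mathcal{J}:\mathcal{P}\to\R,\qquad \mathcal{J}(p)=J_p(h_p).
\]

\subsection{The gauge condition}

Write $h=h_p$, $\hat g=g_p+h$ and $\xi=Bh$. Equation \eqref{eq:reduced} and the Bianchi identity for $\hat g$ give
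\[
B_{\hat g}T_h^{-1}(\delta^*\xi-\kappa_\lambda)=0,\qquad\text{where}\quad B_{\hat g}T_h^{-1}=B+h*\nabla+\nabla h*\,.
\]
In view of \eqref{eq:ident} and \eqref{eq:error}, it follows that
\[
\nz{P\xi}\leq2\nz{B\kappa_\lambda}+o(1)\nt\xi+o(n^2)|\lambda| .
\]
Here and below, $o(1)$ may depend on $D_1$. Since $BH_i=0$, the form $B\kappa_i$ is supported in $\{D_1\leq|y|\leq2D_1\}$, where it is $O(\ell^{-3}D_1^{-3})$. Hence $\nz{B\kappa_i}\lesssim n^2D_1^{-1/8}$. Proposition~\ref{pr:linear}--(ii) yields
\begin{equation}\label{eq:xi}
\nt\xi\leq n^2\big(CD_1^{-1/8}+o(1)\big)|\lambda|,
\end{equation}
with $C$ independent of $D_1$. In particular, if $\lambda=0$ then $\xi=0$, and so $E(\hat g)=0$.

\subsection{Critical points of the reduced function}\label{ss:critical}

We claim that, for a suitable $D_1$ and large $n$, we have $\lambda=0$ at every interior critical point of $\mathcal{J}$.

Move the orbit in one cusp with velocity $\ell v$, as in Lemma~\ref{le:charts}--(iii). We identify $M_{p(0)}$ with $M_{p(t)}$ by a diffeomorphism which is the identity of $\bar X$ outside $\{|y|\leq3\}$ and the identity of $\Sch$ on $\{|y|\leq2\}$. In between we interpolate in the coordinates $(y,x)$, using $\chi(|y|-1)$. A dot denotes the derivative at $t=0$.

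The tensor $\dot g$ is supported in $\{|y|\leq3N\}$. On $\{|y|<N\}$, Lemma~\ref{le:charts} gives
\begin{equation}\label{eq:gdot}
\ell^{-2}\dot g=\mathcal{L}_Zg_\Sch+O(1/n),\qquad Z=-(1-\chi(|y|-1))\,v .
\end{equation}
On the gluing region, $\dot g$ is the derivative of $\chi(|y|/N)(\ell^2g_\Sch-\Psi_p^*\bar g)$, which is $O(N^{-2}+1/n)$ with respect to $g$. The same reasoning applies to first derivatives. Since $N^2\leq n$, we conclude that
\[
|\dot g|+s|\nabla\dot g|\lesssim\sigma^2 .
\]

Now differentiate $\mathcal{J}$. The term $I(g+h)$ depends only on the sum $g+h$. By \eqref{eq:reduced} and the fact that $\kappa_\lambda$ is trace-free,
\[
I'(\hat g)k=-\langle\kappa_\lambda,k\rangle_{L^2}+\langle\xi,Bk\rangle_{L^2}\qquad\text{for every }k .
\]
Therefore
\begin{equation}\label{eq:Jdot}
\dot{\mathcal{J}}=-\langle\kappa_\lambda,\dot g+\dot h\rangle_{L^2}+\langle\xi,B\dot g\rangle_{L^2}+O\Big(\int|\xi|\,\big(|\dot g||\nabla h|+|\nabla\dot g||h|\big)\Big).
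\end{equation}

The last two terms are bounded by a constant times
\[
\nt\xi\int_{\{|y|\leq3N\}}s^{-1}\sigma^{11/4}\lesssim\ell^3\nt\xi\lesssim\ell^2\big(D_1^{-1/8}+o(1)\big)|\lambda|,
\]
where we used \eqref{eq:xi}. Differentiating the relations $h\perp\kappa$ gives
\[
|\langle\kappa_i,\dot h\rangle_{L^2}|\leq C(D_1)\,\ell^2\nt h=o(\ell^2).
\]

It remains to compute $\langle\kappa_i,\dot g\rangle_{L^2}$, which is zero in the other cusps. On $\Sch$ we have $Z+\sum_jv_j\nabla u_j=O(|y|^{-1})$, and $H_i$ is divergence-free. Integration by parts gives $\langle H_i,\mathcal{L}_Zg_\Sch\rangle_{L^2(\Sch)}=-2c_0v_i$. Replacing $H_i$ by $\kappa_i$ changes this by $O(1/D_1)$. By \eqref{eq:gdot} and \eqref{eq:Jdot},
\[
\Big|\ell^{-2}\dot{\mathcal{J}}-2c_0\sum_{i=1}^3\lambda_iv_i\Big|\leq\big(CD_1^{-1/8}+o(1)\big)|\lambda| .
\]
Here the $\lambda_i$ belong to the chosen cusp, and $C$ is independent of $D_1$. The estimate holds for every cusp and every unit vector $v$. Fixing $D_1$ large and then taking $n$ large proves the claim.

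\subsection{Existence of a critical point}

We show that
\begin{equation}\label{eq:expansion}
\mathcal{J}(p)=I(\bar g)-\sum_{\text{cusps}}\ell(p)^2+o(n^{-4}).
\end{equation}

First we compare $\mathcal{J}(p)$ with $I(g_p)=J_p(0)$. We have
\[
\Phi(th)=(1-t)E(g_p)+t\Phi(h)+Q(th)-tQ(h),
\]
and $G\Phi(h)=\kappa_\lambda$ is orthogonal to $h$. Integrating $J_p'(th)h$ over $[0,1]$ gives
\[
|\mathcal{J}(p)-I(g_p)|\lesssim\nt h\int|E(g_p)|\,\sigma^{3/4}+\nt h^3\int s^{-2}\sigma^{9/4}.
\]
The three regions on which $E(g_p)\neq0$ contribute $O(n^{-8}N^3)$, $O(n^{-4}N^{-3/4})$ and $O(n^{-21/4})$ to the first integral. In the second integral the tubes contribute $O(n^{-4})$. By \eqref{eq:rd}, the rest of $\{d\leq1\}$ contributes $O(n^{-21/4}\log n)$, and $\{d\geq1\}$ contributes $O(n^{-21/4})$. Since $\nt h\to0$, we obtain $\mathcal{J}(p)=I(g_p)+o(n^{-4})$.

Next, $g_p$ and $\bar g$ differ only on $\{|y|\leq2N\}$, which has volume $O(n^{-8}N^3)=o(n^{-4})$. On this set $\bar g$ has bounded scalar curvature, and $g_p$ is scalar-flat for $|y|\leq N$. On the annulus $\{N\leq|y|\leq2N\}$, \eqref{eq:iso} and Lemma~\ref{le:charts} give
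\[
\ell^{-2}g_p=|dy|^2+dx^2+F\,(|dy|^2-dx^2)+O(N^{-2}+N/n),\qquad F=\frac{2m\,\chi(|y|/N)}{|y|},
\]
with the corresponding estimates for derivatives. The scalar curvature of this metric is
\[
-\textstyle\sum_i\partial_{y_i}^2F+O\big(N^{-4}+(nN)^{-1}\big).
\]
Its integral over the annulus is
\[
4\pi N^2F'(N)+O(N^{-1}+N^2/n)=-8\pi m+o(1)=-1+o(1).
\]
Multiplying by $\ell^2$ proves \eqref{eq:expansion}.

By \eqref{eq:expansion} and Lemma~\ref{le:charts}--(i),
\[
n^4\mathcal{J}(p)=\mathrm{const}-4\pi^2\sum_{\text{cusps}}(nd)^2+o(1),
\]
where the constant is independent of $p$. On the boundary of $\mathcal{P}$ we have $nd=1$ in some cusp. Hence, for large $n$, the maximum of $\mathcal{J}$ on the compact set $\mathcal{P}$ is attained in the interior. At such a point $\lambda=0$, and $\hat g=g_p+h_p$ satisfies $\rho=-3\hat g$.

By Remark~\ref{re:diffeo}, $\hat g$ is a metric on $M(X,\mathbf a)$. It is uniformly equivalent to $g_p$, so its diameter is comparable to $\log n$. This completes the proof of Theorem~\ref{th:filling}. \qed

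\section{Einstein metrics with prescribed fundamental group}\label{se:groups}

The regular ideal $24$-cell in $\mathbb{H}^4$ is a right-angled polytope of finite volume. We recall its combinatorics (see \cite{KM}). Its facets are indexed by $24$ unit vectors of $\R^4$, which fall into three colours:
\begin{itemize}
\item the \emph{blue} facets $\pm e_i$;
\item the \emph{red} facets $\frac12(\pm1,\pm1,\pm1,\pm1)$ with an even number of minus signs;
\item the \emph{green} facets $\frac12(\pm1,\pm1,\pm1,\pm1)$ with an odd number of minus signs.
\end{itemize}
Two facets meet, orthogonally, exactly when their vectors have inner product $\frac12$. Thus facets of the same colour are disjoint, and each facet meets some facet of each of the other two colours.

The ideal vertices are indexed by the vectors $\pm e_i\pm e_j$ with $i\neq j$. A vertex lies on the six facets whose vectors have inner product $1$ with it. Its link is a cube with one pair of opposite faces of each colour. The blue pair at $\pm e_i\pm e_j$ is $\{\pm e_i,\pm e_j\}$. The two red vectors differ by the signs of the two coordinates other than $i$ and $j$, and so do the two green vectors.

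Let $\mathcal{W}$ be the right-angled Coxeter group generated by the reflections in the facets. The stabilizer of an ideal vertex is a product of three infinite dihedral groups,
\[
\langle\mathsf r,\mathsf r'\rangle\times\langle\mathsf g,\mathsf g'\rangle\times\langle\mathsf b,\mathsf b'\rangle .
\]
Let $\mathcal{W}_b$ be the free product of the eight groups of order two generated by the blue reflections. Define a surjective homomorphism
\[
\theta:\mathcal{W}\to(\Z/2)^2\times\mathcal{W}_b
\]
by sending all red reflections to $(1,0)$, all green reflections to $(0,1)$, and each blue reflection to itself.

We call the vertex $\pm e_i\pm e_j$ \emph{red} if $\{i,j\}$ is one of $\{1,2\}$, $\{2,3\}$, $\{3,4\}$, and \emph{green} otherwise.

\begin{lemma}\label{le:theta}
The kernel of $\theta$ is normally generated in $\mathcal{W}$ by the elements $\mathsf r\mathsf r'$ at the red vertices and the elements $\mathsf g\mathsf g'$ at the green vertices.
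\end{lemma}

\begin{proof}
The relations at the red vertices identify any two red reflections whose vectors differ by the signs of the coordinates $\{3,4\}$, $\{1,4\}$ or $\{1,2\}$. These three sign changes generate all even sign changes, so all red reflections become equal. The same holds for the green reflections, with $\{2,4\}$, $\{2,3\}$ and $\{1,3\}$. The Coxeter relations then say exactly that the red and green generators are central involutions, and that the blue generators are involutions. This is a presentation of $(\Z/2)^2\times\mathcal{W}_b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:groups}]
Every finitely presented group $\pi$ is the fundamental group of a closed connected oriented smooth four-manifold $M_0$. Triangulate $M_0$, and let $\mathcal{V}$ be the set of four-simplices of the barycentric subdivision. The vertices of each of them have types $0,\dots,4$. Let $s_i$ be the involution of $\mathcal{V}$ which sends a simplex to its neighbour across the face opposite the vertex of type $i$.

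Let $\mathcal{W}_b$ act on $\mathcal{V}$, with the facet $e_i$ acting by $s_i$ and the facet $-e_i$ acting by $s_0$, for $i=1,\dots,4$. The action is transitive. Let $\Gamma_b$ be the stabilizer of a simplex, and set
\[
\Gamma=\theta^{-1}(\{0\}\times\Gamma_b),\qquad X=\mathbb{H}^4/\Gamma .
\]

Since $M_0$ is oriented, $\mathcal{V}$ splits into two classes which are interchanged by every $s_i$. Hence every element of $\Gamma$ is a word containing an even number of reflections of each colour. In particular, $\Gamma$ preserves orientation. An element of finite order in $\mathcal{W}$ is conjugate to a product of reflections of distinct colours, so $\Gamma$ is torsion-free. Thus $X$ is an orientable hyperbolic manifold made of $4|\mathcal{V}|$ copies of the $24$-cell.

The cusps of $X$ correspond to pairs formed by an ideal vertex and an orbit of $\langle\mathsf b,\mathsf b'\rangle$ in $\mathcal{V}$. If the orbit has $2k$ elements, the cusp group is conjugate in $\mathcal{W}$ to
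\[
\langle\mathsf r\mathsf r'\rangle\times\langle\mathsf g\mathsf g'\rangle\times\langle(\mathsf b\mathsf b')^k\rangle\cong\Z^3,
\]
which acts by translations on the horospheres. So all the cross-sections are tori. In this cusp let $a_1$ be the generator corresponding to $(\mathsf b\mathsf b')^k$. Let $(a_2,a_3)$ correspond to $(\mathsf r\mathsf r',\mathsf g\mathsf g')$ if the vertex is red, and to $(\mathsf g\mathsf g',\mathsf r\mathsf r')$ if it is green. Put $M=M(X,\mathbf a)$, which is closed and orientable.

We compute $\pi_1(M)$ from \eqref{eq:pi1}. Every $\mathcal{W}$-conjugate of one of the elements in Lemma~\ref{le:theta} is $\Gamma$-conjugate to $a_2^{\pm1}$ in some cusp. Therefore killing all the $a_2$ leaves $\Gamma/\ker\theta=\Gamma_b$. This is the fundamental group of the graph with vertex set $\mathcal{V}$ whose edges are given by the eight blue generators.

Killing the $a_1$ amounts to attaching a disc to this graph along every orbit of every blue pair $\{\pm e_i,\pm e_j\}$ with $i\neq j$. The pairs $\{-e_i,-e_j\}$ give bigons, which identify the four parallel edges associated with $s_0$. The remaining pairs give all the orbits of the groups $\langle s_i,s_j\rangle$ with $0\leq i<j\leq4$. These orbits are the cycles of four-simplices around the triangles of the subdivision. Hence $\pi_1(M)$ is the fundamental group of the two-skeleton of the dual cell decomposition of $M_0$, that is, $\pi_1(M)\cong\pi$.

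By Theorem~\ref{th:filling}, $M$ carries metrics with $\rho=-3g$ and arbitrarily large diameter. Infinitely many of them are pairwise non-homothetic, since a homothety between two such metrics is an isometry. Finally, $\chi(X)$ is a positive multiple of the volume of $X$ by the Chern--Gauss--Bonnet formula. Refining the triangulation therefore makes $\chi(M)$ arbitrarily large.
\end{proof}

Together with \eqref{eq:GB}, Theorem~\ref{th:groups} has the following consequence for quadratic curvature functionals.

\begin{corollary}
Every finitely presented group is the fundamental group of a closed four-manifold with a metric which is critical for $\mathcal{S}$ and for all the functionals $\mathcal{F}_t$, has zero energy for $t=-1/4$, and is an absolute minimizer of $\int_M\|R\|^2\dv_g$.
\end{corollary}

\begin{remark}
In particular, there are closed Einstein four-manifolds whose fundamental group has unsolvable word problem, and every finite group is the fundamental group of a closed Einstein four-manifold of negative scalar curvature. Taking products with smooth hypersurfaces of large degree in complex projective spaces, endowed with their K\"ahler--Einstein metrics, realizes every finitely presented group in each even dimension at least eight as well.

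Theorem~\ref{th:groups} prescribes the fundamental group, but not the manifold. We do not know whether every closed orientable four-manifold admits an Einstein metric after connected sum with sufficiently many copies of $\mathbb{S}^2\times\mathbb{S}^2$.
\end{remark}

\end{document}
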